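# The density of states and long-time diffusion in the weakly disordered Anderson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the Anderson model on $\mathbb Z^2$ and $\mathbb Z^3$ with Gaussian disorder of strength $\lambda$, we prove that the density of states is bounded uniformly in $\lambda$ and converges to the free density as $\lambda\to0$, locally uniformly away from finitely many energies. The main step is a local law, valid in every dimension $d\ge2$, down to the spectral scale $\exp(-\lambda^{-c})$. It also gives time-averaged quantum diffusion up to time $\exp(\lambda^{-c})$, and a stretched-exponential lower bound on the two-dimensional localization length.

## 1. Introduction

Let $H=H_0+\lambda V$ on $\ell^2(\mathbb Z^d)$, $d\ge2$. Here $H_0$ is the adjacency operator, with symbol $\omega(p)=2\sum_j\cos p_j$, and the $V_x$ are independent standard Gaussians. Put $G(z)=(H-z)^{-1}$ and
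$$\mathcal N_\lambda(J)=\mathbb E\langle\delta_0,1_J(H)\delta_0\rangle .$$
By Wegner's estimate [W], $\mathcal N_\lambda$ has a density $\rho_\lambda\le C/\lambda$.

### Previous results

**Density of states.** Wegner's bound diverges as $\lambda\to0$. It is conjectured that $\mathcal N_\lambda(J)\le C|J|$ uniformly in $\lambda$, near energies where the free density is bounded (see [S, FH]). Schenker [S] proved $\mathcal N_\lambda(J)\le C|J|^\alpha$ for $\alpha<1/2$. The best known range is $\alpha<2/3$, due to Fischer and Hasler [FH]. Both results allow general distributions. On $\mathbb Z^d$, the conjecture is known for the exactly solvable Cauchy distribution.

**Diffusion.** Erdős, Salmhofer and Yau [ESY] derived diffusion for $d\ge3$ at times slightly beyond $\lambda^{-2}$. Black, Drogin and Hernández [BDH] proved a local law and time-averaged diffusion, with high probability, up to times $\lambda^{-2-\kappa}$. They allow $\kappa<2/13$ for $d=2$, $\kappa<2/9$ for $d=3$, and $\kappa<1/2$ for large $d$.

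**Localization length.** For $d=2$ the predicted length is $\exp(c\lambda^{-2})$. After the work of Schlag, Shubin and Wolff [SSW], the best lower bound is $\lambda^{-2-1/13+o(1)}$, for most eigenfunctions [BDH]. Stretched-exponential bounds are known for band matrices (Lai and Yang [LY]).

According to [LY], recent preprints of OpenAI claim pure point spectrum for $d=2$ and an interval of absolutely continuous spectrum for $d\ge3$, leaving the quantitative questions open. I know those preprints only through that account and do not use them.

### New results

Fix a compact interval
$$I\subset(-2d,2d)\setminus\big(\{0\}\cup(2d+4\mathbb Z)\big).$$
Constants, including those in $\lesssim$ and $O(\cdot)$, depend only on $d$ and $I$. Unless stated otherwise, $\lambda\le\lambda_0(d,I)$. With $dp$ the normalized measure on the momentum torus, set
$$\rho_0(E)=\int\delta(\omega-E)\,dp,\qquad \nu(E)=\int|\nabla\omega|^2\delta(\omega-E)\,dp,$$
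$$n=\lambda^{-1/(100d)},\qquad \mathcal D=\{z=E+i\eta:\ E\in I,\ 0<\eta\le\lambda^2\}.$$

Both $\rho_0$ and $\nu$ are smooth and positive near $I$. So $m(\zeta)=\int(\omega-\zeta)^{-1}dp$ is $C^1$ up to the real axis there. By the contraction principle, for $z\in\mathcal D$ the equation
$$\zeta=z+\lambda^2m(\zeta)$$
has a unique solution near $z$ in the upper half-plane, and this solution is Lipschitz in $z$. Define
$$M=(H_0-\zeta)^{-1},\qquad \theta=m(\zeta),\qquad a=\operatorname{Im}\theta,\qquad \mu=\operatorname{Im}\zeta,\qquad r_0=\mu/a .$$
Then $a=\pi\rho_0(E)+O(\lambda^2)$, $\mu=\eta+\lambda^2a\asymp\lambda^2$, and $\sum_x|M_{0x}|^2=1/r_0$.

**Theorem 1.** Let $d\in\{2,3\}$. Then $|\mathbb EG_{0x}(z)-M_{0x}|\le3n^{-8}$ for all $z\in\mathcal D$ and $x\in\mathbb Z^d$. Consequently
$$\|\rho_\lambda-\rho_0\|_{L^\infty(I)}\le\lambda^{2/(25d)} .$$
Moreover, $\mathcal N_\lambda(J)\le C|J|$ for **all** $\lambda>0$ and all intervals $J\subset I$.

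For $d\ge4$, $\mathcal N_\lambda(J)\le C|J|\log^{100d}(2+1/|J|)$ for all such $\lambda$ and $J$.

**Theorem 2.** Let $d\ge2$. Statements (a) and (b) hold with probability at least $1-e^{-cn^2}$.

(a) $|G_{xy}(z)-M_{xy}|\le2n^{-8}$ for all $z\in\mathcal D$ with $\eta\ge e^{-n}$, all $|x|\le e^n$, and all $y$.

(b) Every normalized eigenfunction with eigenvalue in $I$ satisfies $|\psi(x)|^2\le Ce^{-n}$ for $|x|\le e^n$. In particular, no ball of radius $e^{n/(2d)}$ in this region carries more than $Ce^{-n/2}$ of its mass.

(c) For $z\in\mathcal D$ with $\eta\ge e^{-n}$, the Drude formula holds:
$$\eta^2\sum_x|x|^2\,\mathbb E|G_{0x}(z)|^2=\big(1+O(n^{-3})\big)\frac{\pi\nu(E)}{2(\eta+\pi\lambda^2\rho_0(E))}.$$

(d) Let $x_T$ have the law $\mathbb P(x_T=x)=T^{-1}\int_0^\infty e^{-t/T}\,\mathbb E|(e^{-itH})_{x0}|^2dt$. If $\lambda\to0$ with $\lambda^2T\to\infty$ and $2T\le e^n$, then for every $q\in\mathbb R^d$,
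$$\mathbb E\,e^{iq\cdot\lambda x_T/\sqrt T}\longrightarrow\int\frac{\rho_0(E)\,dE}{1+\beta(E)|q|^2},\qquad \beta=\frac{\nu}{2\pi d\rho_0^2}.$$

The limit in (d) is the law of a Brownian motion at an exponential time, with diffusion constant $\beta(E)$ and $E$ drawn from $\rho_0$.

Theorem 1 settles the conjecture for Gaussian disorder in dimensions two and three, away from finitely many energies. For $d\ge4$ it gives every Hölder exponent below $1$, but misses the conjecture by a logarithmic factor. The exponent $1/(100d)$ is not optimized.

### Method

Disertori and Lager [DL], following [DPS], reach the real axis for band matrices by translating Gaussian integration variables into the complex plane. The translation gives the propagator a mass. They control the resulting complex weight on blocks slightly larger than the correlation length.

We apply this idea to the potential itself, without supersymmetry. (Deformations of the potential at large disorder go back to [CFS].) Creating absorption $\eta$ on a block of radius $\ell$ costs a weight $\exp(C\eta^2\ell^d/\lambda^2)$. The correlation length is the diffusive length $\lambda^{-1}\eta^{-1/2}$. So a single block suffices, at almost no cost, once $\eta\ll\lambda^4$ for $d=2$ or $\eta\ll\lambda^{10}$ for $d=3$. This is carried out in Section 5.

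These scales lie far below the known local laws. To reach them we start from the massive propagator $M$ and remove its mass gradually, using the characteristic flow of [P, vSW, YY]. The $\ell^4$ norm of $G$ was used as a control parameter in [BDH]. For band matrices, [LY] close the flow at the two-resolvent level using operator norms. Here the flow closes because of an exact cancellation for the diagonal error (Step 2 below), and a *relative* estimate on the Dirichlet form with conductances $|G_{xy}|^2$ (Step 5).

## 2. Free estimates

Put $\phi(k)=r_0\sum_x|M_{0x}|^2(1-\cos k\cdot x)$.

**Lemma 3.** Uniformly in $z\in\mathcal D$:

1. $|M_{0x}|\lesssim(1+|x|)^{-1/3}$.
2. $\phi(k)\gtrsim |k|^2/(\mu^2+|k|^2)$ for $k\in[-\pi,\pi]^d$.
3. $r_0\sup_k\big|\sum_xM_{0x}^2e^{ik\cdot x}\big|\to0$ as $\lambda\to0$.
4. $\sum_x|x|^2|M_{0x}|^2=(1+O(\lambda^2))\,\pi\nu(E)/(2\mu^3)$, and $\sum_x|x|^4|M_{0x}|^2\lesssim\mu^{-5}$.

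*Proof.* Write $g=(\omega-\zeta)^{-1}$ and $F_E=\{\omega=E\}$. For $E$ near $I$, $F_E$ is a smooth hypersurface.

(1) We first show that $F_E$ has a nonzero principal curvature at every point $p$. Otherwise the form $\operatorname{diag}(\cos p_j)$ vanishes on $N^\perp$, where $N=(\sin p_j)_j\ne0$. It then equals $Nb^{\mathsf T}+bN^{\mathsf T}$ for some $b$, and $b\neq0$ because $E\ne0$. The range of this matrix contains $N$, so no $\cos p_j$ vanishes. Its rank is at most two, so $d=2$. The vanishing condition now reads
$$(\cos p_1+\cos p_2)(1-\cos p_1\cos p_2)=0,$$
which forces the excluded values $E\in\{0,\pm4\}$.

On a compact hypersurface with this curvature property, smooth measures have Fourier transform $O(|x|^{-1/2})$, uniformly in compact smooth families [L]. So $f_x(E')=\int e^{ip\cdot x}\delta(\omega-E')dp$ satisfies $|f_x|\lesssim(1+|x|)^{-1/2}$ near $I$. Using $\omega$ as a local coordinate also gives $|f_x'|\lesssim1+|x|$.

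Let $\chi$ be a smooth cutoff equal to $1$ near $I$ and supported where these bounds hold. Subtracting $f_x(\operatorname{Re}\zeta)$ on $|E'-\operatorname{Re}\zeta|\le c(1+|x|)^{-2}$, we get
$$\Big|\int\frac{\chi(E')f_x(E')}{E'-\zeta}dE'\Big|\lesssim\frac{\log(2+|x|)}{(1+|x|)^{1/2}}.$$
The remaining symbol $(1-\chi(\omega))g$ is uniformly smooth, so its Fourier coefficients decay rapidly.

(2) We have
$$\Delta_k(p):=\omega(p+k)-\omega(p)=\sum_j(\alpha_j\sin p_j+\alpha_j'\cos p_j),\qquad |\alpha|^2+|\alpha'|^2\asymp|k|^2 .$$
No nonzero trigonometric polynomial of this form vanishes on $F_E$. Indeed, reflections of coordinates would give $\alpha=0$, transpositions would make all $\alpha'_j$ equal, and then $E\ne0$ gives $\alpha'=0$. By compactness, $\int\Delta_k^2\,\delta(\omega-E')dp\gtrsim|k|^2$ for $E'$ near $I$.

By Plancherel, $\phi(k)=\frac{r_0}2\int|g(p+k)-g(p)|^2dp$. On the shell $|\omega-\operatorname{Re}\zeta|\le\mu$, the integrand is at least $c\Delta_k^2/(\mu^2(\mu^2+|k|^2))$. Integrating over the shell proves (2).

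(3) The sum equals $\int g(p)g(p+k)dp$. Use $(AB)^{-1}=\int_0^1(uA+(1-u)B)^{-2}du$ and shift $p$. The sum becomes $\int_0^1\Psi_u\,du$, where
$$\Psi_u=\int\Big(2\sum_j\gamma_j\cos p_j-\zeta\Big)^{-2}dp,\qquad \gamma_j=|u+(1-u)e^{ik_j}|\ge|2u-1| .$$
If $4\sum_j\gamma_j\le|\operatorname{Re}\zeta|$, then $\Psi_u=O(1)$. Otherwise some $\gamma_j\ge c$, and we use
$$\Psi_u=-\int_0^\infty te^{it\zeta}\prod_jJ_0(2\gamma_jt)\,dt,\qquad |J_0(t)|\le\min(1,t^{-1/2}).$$
In both cases $\mu|\Psi_u|\lesssim|2u-1|^{-1/2}$.

Take any sequence with $\lambda\to0$, $\zeta\to E\in I$ and $k\to k_*$. For $u\neq1/2$, the critical values of $2\sum_j\gamma_j(u,k_*)\cos p_j$ are $2\sum_j\pm\gamma_j(u,k_*)$. They are analytic in $u$ on $[0,\frac12)$ and $(\frac12,1]$, and differ from $E$ at $u=0,1$. So $E$ is not a critical value for almost every $u$.

For such $u$, the law of $2\sum_j\gamma_j\cos p_j$ has a density bounded in $C^2$ near $E$, eventually along the sequence. Hence $\Psi_u$ stays bounded. Dominated convergence and compactness prove (3).

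(4) By Plancherel, the first sum is $\int\nu(E')|E'-\zeta|^{-4}dE'$, and $\nu$ is smooth near $I$. The second bound follows from $|\nabla^2g|\lesssim\mu^{-2}|g|$. ∎

## 3. The flow on a large torus

Fix $z\in\mathcal D$ with $\eta\ge e^{-n}$. Let $L=\lceil e^{3n}\rceil$ and $\Lambda=(\mathbb Z/L\mathbb Z)^d$, identified with a cube centered at $0$. Note that $\log|\Lambda|\lesssim n$.

For any real potential on $\mathbb Z^d$ or $\Lambda$, and $0<\eta\le1$, the Combes–Thomas bound [AW, Ch. 10] states that
$$|G_{xy}(E+i\eta)|\le C\eta^{-1}e^{-c\eta|x-y|}.\tag{1}$$
Call a quantity *negligible* if it is $O(\exp(-e^{n/2}))$. By (1) and the resolvent identity, passing between $\mathbb Z^d$ and $\Lambda$ changes $G_{xy}$ and $M_{xy}$ negligibly when $|x|\le e^n$ and $y\in\Lambda$. For such $x$ and for $y\notin\Lambda$, both entries are negligible. In particular, Lemma 3(1)–(3) holds on $\Lambda$, with $k$ in the dual lattice.

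In this section all operators act on $\Lambda$. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_{\infty\to\infty}$ for the largest absolute row sum, and $\circ$ for the entrywise product. Functions are identified with diagonal matrices when they appear inside matrix products.

### 3.1 Setup

Let $B_x(t)$, $x\in\Lambda$, be independent standard Brownian motions. For $0\le t\le\lambda^2$, put
$$G=G_t=(H_0+B(t)-\zeta+t\theta)^{-1},\qquad r=r_t=r_0-t,\qquad s=r/r_0 .$$
Initially $G=M$, and at $t=\lambda^2$ it has the law of $G(z)$. The spectral parameter has imaginary part $ar$, and
$$\int_0^{\lambda^2}\frac{dt}r=\log\frac\mu\eta\le n .$$
Set $\varepsilon_x=G_{xx}-\theta$, which is negligible at $t=0$. Itô's formula gives
$$dG=-G\,dB\,G+G\varepsilon G\,dt.\tag{2}$$
Since $G$ is symmetric, we have the Ward identity
$$G\bar G=\bar GG=\frac{\operatorname{Im}G}{ar}.\tag{3}$$

For a real symmetric matrix $A$, let $(\operatorname{Lap}(A)f)_x=\sum_yA_{xy}(f_x-f_y)$. Its quadratic form on real $f$ is $\frac12\sum_{x,y}A_{xy}(f_x-f_y)^2$. Define
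$$K=r\,G\circ G,\qquad S=r\,G\circ\bar G,\qquad \mathcal L=\operatorname{Lap}(S).$$

Let $P=1-\mathcal L|_{t=0}$. It differs from $S|_{t=0}$ by a negligible multiple of the identity. It is a symmetric, translation-invariant stochastic matrix, and $1-\hat P=\phi$ up to a negligible error. Our approximation to $\mathcal L$ is
$$\mathcal L^\circ=\frac{1-P}{1-(1-s)P},\qquad\text{which solves}\qquad \frac{d\mathcal L^\circ}{dt}=\frac{\mathcal L^\circ-(\mathcal L^\circ)^2}r .$$
Put $S^\circ=1-\mathcal L^\circ$. Let $U=(\mathcal L^\circ)^{-1/2}$ on functions of mean zero and $U=0$ on constants, and set
$$X=U(\mathcal L-\mathcal L^\circ)U .$$
Both $\mathcal L$ and $\mathcal L^\circ$ annihilate constants, so $\|X\|$ is the relative error between their quadratic forms.

**Proposition 4.** With probability at least $1-e^{-cn^2}$, the following hold for all $t\le\lambda^2$:
$$\max_{x,y}|G_{xy}-M_{xy}|\le n^{-8},\tag{B1}$$
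$$r\max_x\|G\delta_x\|_4^4\le n^{-24},\tag{B2}$$
$$\|K\|\le\tfrac12,\tag{B3}$$
$$\|X\|\le n^{-3}.\tag{B4}$$

### 3.2 Deterministic bounds

Let $R=n^{45}$, so that $R^{d+2}\le\lambda^{-1}$. Splitting the sum at $|x|=R$ and using Lemma 3(1),
$$r_0\|M\delta_0\|_4^4\lesssim\lambda^2R^d+R^{-2/3}\lesssim n^{-30}.\tag{4}$$
Since $d\ge2$, we have $|\Lambda|^{-1}\sum_{k\ne0}|k|^{-2}\lesssim\log L$. Lemma 3(2) and (4) therefore give
$$\Xi:=\frac1{|\Lambda|}\sum_{k\ne0}\frac{s\hat P(k)^2}{1-\hat P(k)}\lesssim s\big(\|P\delta_0\|_2^2+\mu^2n\big)\lesssim rn^{-30}.$$

Now $\max\{s,(1-\hat P)/2\}\le1-(1-s)\hat P\le2$. The symbol of $S^\circ$ is $s\hat P/(1-(1-s)\hat P)$. For $k\ne0$, the symbol of $U^2$ is $1+s\hat P+s\hat P^2/(1-\hat P)$. It follows that
$$\tfrac12(1-P)\le\mathcal L^\circ\le2,\qquad \|S^\circ\delta_0\|_2^2\le2\Xi+|\Lambda|^{-1}\lesssim rn^{-30},\tag{5}$$
$$\|U\varphi\|_2^2\le2\|\varphi\|_2^2+Crn^{-30}\|\varphi\|_1^2\qquad\text{for all }\varphi.\tag{6}$$

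### 3.3 Two martingale inequalities

Both inequalities are standard; see [T] for the matrix method.

**Lemma 5.** Each of the following conclusions fails with probability at most $e^{-cn^2}$.

(i) Let $Y_t=\int_0^t\sum_vA_v\,dB_v$, where the $A_v$ are adapted square matrices of size at most $|\Lambda|$. Suppose $\|\sum_vA_vA_v^*\|$ and $\|\sum_vA_v^*A_v\|$ are at most $\sigma^2/r$, with $\sigma$ a deterministic constant. Then $\sup_t\|Y_t\|\le n^{3/2}\sigma$.

(ii) Let $N$ be a continuous complex martingale with $N_0=0$ and $\langle N\rangle\le1$. Then $|N_t|^2\le n^2(\langle N\rangle_t+|\Lambda|^{-1})$ for all $t$.

*Proof.* (i) Pass to the Hermitian dilation. For Hermitian matrices, $\partial_u^2\operatorname{Tr}e^{Y+uA}|_{u=0}\le\operatorname{Tr}(A^2e^Y)$. Hence
$$\exp\Big(-\tfrac12\alpha^2\sigma^2\int_0^t\frac{dt'}{r_{t'}}\Big)\operatorname{Tr}e^{\alpha Y_t}$$
is a positive supermartingale. Taking $\alpha=\sqrt n/\sigma$, the maximal inequality bounds the failure probability by $2|\Lambda|e^{-n^2/2}$.

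(ii) Apply the bound $\mathbb P(\exists t:|N_t|\ge x,\ \langle N\rangle_t\le b)\le4e^{-x^2/(4b)}$ with $x^2=n^2b/2$, for the $O(n)$ values $b=2^j|\Lambda|^{-1}\le2$, $j\ge0$. ∎

### 3.4 Proof of Proposition 4

By (4) and Lemma 3(3), (B1)–(B4) hold strictly at $t=0$, and initially $\|K\|\le1/4$. Let $\tau$ be the first time one of them becomes an equality, or $\lambda^2$ if there is no such time. All estimates below are for $t\le\tau$, and all martingales are stopped at $\tau$.

We apply Lemma 5 to $O(|\Lambda|^2)$ martingales, so the total failure probability is at most $e^{-c'n^2}$. On the remaining event we show that all four inequalities are strict at $\tau$. By continuity, this proves the proposition.

**Consequences of the bootstrap.** By (B1) and (3),
$$|G_{xy}|\lesssim1,\qquad \|\varepsilon\|_\infty\lesssim n^{-8},\qquad \|G\|\lesssim r^{-1},\qquad \sum_yS_{xy}=1+O(n^{-8}).\tag{7}$$
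In particular, $\|G\delta_x\|_2\lesssim r^{-1/2}$ and $\|S\|\lesssim1$. For any function $f$,
$$\|GfG\delta_x\|_p\lesssim\|f\|_\infty\, r^{-1-1/p},\qquad p=2,4,\infty.\tag{8}$$
The case $p=\infty$ is Cauchy–Schwarz, the case $p=2$ uses $\|G\|\lesssim1/r$, and $p=4$ follows by interpolation. Hence the symmetric matrix $\mathcal F=2r^2\,G\circ(G\varepsilon G)$ satisfies
$$\|\mathcal F\|\le\|\mathcal F\|_{\infty\to\infty}\lesssim n^{-8}.\tag{9}$$

For $v\in\Lambda$, let $D_v$ be the diagonal matrix with entries $G_{xv}$. By (B2),
$$\|D_v(\operatorname{Im}G)D_v^*\|_{\rm HS}^2\le\frac1r\sum_{x,y}|G_{xv}|^2S_{xy}|G_{yv}|^2\le\frac{\|S\|}r\|G\delta_v\|_4^4\lesssim n^{-24}r^{-2}.$$
Combining this with (3), and using the symmetry of $G$,
$$\|GD_v\|^2=\|D_vG\|^2=\|D_v\bar G\|^2\lesssim n^{-12}r^{-2}.\tag{10}$$

**Step 1: improving (B3).** By (2) and Itô's formula,
$$dK=(K^2-K+\mathcal F)\frac{dt}r+\sum_vK_v\,dB_v,\qquad K_v=-2rD_vGD_v.\tag{11}$$
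By (10),
$$\sum_vK_vK_v^*\le Cn^{-12}\sum_vD_vD_v^*\le Cn^{-12}/r,$$
and likewise for $\sum_vK_v^*K_v$. Lemma 5(i) shows that the martingale part $Y$ of (11) satisfies $\sup\|Y\|\lesssim n^{-9/2}$.

Equation (11) says that $d(K/r)=(K^2+\mathcal F)\,dt/r^2+dY/r$. We have $r_t\int_0^tr^{-2}dt'=1-s$. Integration by parts gives $\|r_t\int_0^tdY/r\|\le2\sup\|Y\|$. Therefore
$$\|K\|\le\tfrac s4+(1-s)\big(\tfrac14+Cn^{-8}\big)+Cn^{-9/2}<\tfrac12 .$$

**Step 2: the diagonal error.** Let $W=(1-K)^{-1}$, so $\|W\|\le2$. Since $|K_{xy}|=S_{xy}$,
$$\|K^j\|_{\infty\to\infty}\le\min\{(1+Cn^{-8})^j,\ |\Lambda|^{1/2}2^{-j}\}.$$
Summing over $j$ gives $\|W\|_{\infty\to\infty}\lesssim n$. So the vector $u=W\varepsilon$ satisfies $\|u\|_\infty\lesssim n^{-7}$.

The diagonal of (2) reads
$$d\varepsilon_x=-\sum_vG_{xv}^2\,dB_v+(K\varepsilon)_x\frac{dt}r .$$
Differentiating $(1-K)u=\varepsilon$ gives $(1-K)\,du=d\varepsilon+dK\,u+dK\,du$. The leading drifts cancel exactly, because $K\varepsilon+(K^2-K)u=0$. What remains is
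$$du=\sum_vW\xi_v\,dB_v+W\Big(\frac{\mathcal Fu}r+\sum_vK_vW\xi_v\Big)dt,\tag{12}$$
where
$$\xi_v(x)=-G_{xv}^2-2rG_{xv}(GuG)_{xv}.$$
By (B2), (8) and Hölder's inequality,
$$\|\xi_v\|_2\lesssim n^{-12}r^{-1/2}+r\cdot n^{-6}r^{-1/4}\cdot n^{-7}r^{-5/4}\lesssim n^{-12}r^{-1/2}.$$

Since $\xi_v(x)=\xi_x(v)$, Minkowski's inequality gives $\big(\sum_v|(W\xi_v)_x|^2\big)^{1/2}\lesssim n^{-11}r^{-1/2}$. By Lemma 5(i), each coordinate of the martingale in (12) is $O(n^{-19/2})$.

By (9), the first drift in (12) integrates to $O(n^{-13})$. For the second drift, Cauchy–Schwarz gives
$$|(K_v\varphi)_x|\le2|G_{xv}|\,(S^2)_{xv}^{1/2}\,\|\varphi\|_2 .$$
Applying Cauchy–Schwarz again in $v$, and using (7),
$$\Big|\sum_v(K_vW\xi_v)_x\Big|\lesssim r^{-1/2}\max_v\|\xi_v\|_2\lesssim n^{-12}/r .$$
So the second drift integrates to $O(n^{-10})$. The initial value of $u$ is negligible, and therefore
$$\|\varepsilon\|_\infty=\|(1-K)u\|_\infty\lesssim\|u\|_\infty\lesssim n^{-19/2}.\tag{13}$$

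**Step 3: improving (B1).** Write (2) as
$$G=M+N+\int_0^tG\varepsilon G\,dt',\qquad \langle N_{xy}\rangle_t=\int_0^t(S^2)_{xy}\frac{dt'}{r^2}.\tag{14}$$
By (B2), $(S^2)_{xy}\le\|S\delta_x\|_2\|S\delta_y\|_2\le rn^{-24}$, so $\langle N_{xy}\rangle\le n^{-23}$. Lemma 5(ii), (8) and (13) give
$$|G_{xy}-M_{xy}|\lesssim n^{-21/2}+n\cdot n^{-19/2}\lesssim n^{-17/2}.$$

**Step 4: improving (B2).** By (7), (B4) and (5), $\|S-S^\circ\|\lesssim n^{-3}$. Young's inequality, (5) and (B2) give
$$\|S^2\delta_x\|_2\le\|S^\circ\delta_0\|_2\|S\delta_x\|_1+Cn^{-3}\|S\delta_x\|_2\lesssim n^{-15}r^{1/2}.$$
Now take the $\ell^2$ norm in $y$ of the bound on $|N_{xy}|^2$ from Lemma 5(ii). This yields
$$\|N\delta_x\|_4^2\le n^2\Big(\int_0^t\|S^2\delta_x\|_2\frac{dt'}{r^2}+1\Big)\lesssim n^{-13}r^{-1/2},$$
where we used $r\lesssim\lambda^2$. Inserting this, (4) and (8) into (14), we obtain
$$r^{1/4}\|G\delta_x\|_4\lesssim n^{-15/2}+n^{-13/2}+n^{-8}.$$
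Thus the left side of (B2) is $O(n^{-26})$.

**Step 5: improving (B4).** Itô's formula gives
$$dS_{xy}=(S^2-S)_{xy}\frac{dt}r+2r\operatorname{Re}\big(\bar G_{xy}(G\varepsilon G)_{xy}\big)dt-2r\sum_v\operatorname{Re}(\bar G_{xy}G_{xv}G_{vy})\,dB_v.\tag{15}$$

*The drift.* Let $f$ be real, and put $d_v=\sum_yS_{vy}=1+O(n^{-8})$. Expanding $f_x-f_y=(f_x-f_v)-(f_y-f_v)$ gives
$$\begin{aligned}\langle f,\operatorname{Lap}(S^2)f\rangle&=\sum_{x,v}d_vS_{xv}(f_x-f_v)^2-\|\mathcal Lf\|_2^2\\&=(2+O(n^{-8}))\langle f,\mathcal Lf\rangle-\|\mathcal Lf\|_2^2 .\end{aligned}$$
The second drift in (15) contributes $r\operatorname{Re}\langle[f,G],[f,G\varepsilon G]\rangle_{\rm HS}$ to the form. Since $f$ commutes with $\varepsilon$,
$$[f,G\varepsilon G]=[f,G]\varepsilon G+G\varepsilon[f,G].$$
Also $r\|[f,G]\|_{\rm HS}^2=2\langle f,\mathcal Lf\rangle$. So this contribution is $O(n^{-8}/r)\langle f,\mathcal Lf\rangle$. Altogether,
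$$d\mathcal L=(\mathcal L-\mathcal L^2+\mathcal E)\frac{dt}r+\sum_vA_v\,dB_v,\qquad \pm\mathcal E\le Cn^{-8}\mathcal L,\tag{16}$$
where $A_v$ is $\operatorname{Lap}$ of the coefficient of $dB_v$ in (15).

*The noise.* We claim that
$$\Big\|\sum_v(UA_vU)^2\Big\|\lesssim n^{-12}/r.\tag{17}$$
Let $f=Uf_0$ with $f_0$ a real unit vector. Then $\langle f,\mathcal L^\circ f\rangle\le1$ and $\langle f,\mathcal Lf\rangle\le2$. We must bound $\sum_v\|UA_vf\|_2^2$.

Set $b_v(x)=G_{xv}(f_x-f_v)$, so that $\sum_v\|b_v\|_2^2=2\langle f,\mathcal Lf\rangle/r\le4/r$. The same expansion of $f_x-f_y$ gives
$$A_vf=2r\operatorname{Re}(\varphi_v-\varphi_v'),\qquad \varphi_v=D_v\bar Gb_v,\qquad \varphi_v'(x)=b_v(x)(\bar GG)_{xv}.$$
By (3), $|(\bar GG)_{xv}|\lesssim|G_{xv}|/r$. Cauchy–Schwarz and (10) therefore give
$$\sum_v\big(\|\varphi_v\|_1^2+\|\varphi_v'\|_1^2\big)\lesssim r^{-4},\qquad \sum_v\|\varphi_v\|_2^2\lesssim n^{-12}r^{-3},$$
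$$\sum_v\|\varphi_v'\|_2^2\lesssim r^{-2}\sum_{x,v}|G_{xv}|^4(f_x-f_v)^2 .$$

Split the last sum at $|x-v|=R$. For $|x-v|>R$, (B1) and Lemma 3(1) give $|G_{xv}|^2\lesssim n^{-16}$, so these terms contribute $O(n^{-16}/r)$. For $|x-v|\le R$, use $|G_{xv}|\lesssim1$, Plancherel, the bound $1-\hat P(k)\gtrsim|k|^2$, and (5). These terms contribute at most
$$CR^{d+2}\langle f,(1-P)f\rangle\lesssim\lambda^{-1}\lesssim n^{-12}/r .$$
Now (6) yields
$$\sum_v\|UA_vf\|_2^2\lesssim r^2\big(n^{-12}r^{-3}+rn^{-30}r^{-4}\big),$$
which proves (17). By Lemma 5(i), $Y'=\int\sum_vUA_vU\,dB_v$ satisfies $\sup\|Y'\|\lesssim n^{-9/2}$.

*Stability.* We have $dU=-\frac12(1-\mathcal L^\circ)U\,dt/r$. Together with (16), this gives
$$dX=\Big(-\tfrac12(\mathcal L^\circ X+X\mathcal L^\circ)-X\mathcal L^\circ X+U\mathcal EU\Big)\frac{dt}r+dY' .$$
Hence $Z=X-Y'$ starts at $0$ and solves
$$r\,\dot Z=-\tfrac12(\mathcal L^\circ Z+Z\mathcal L^\circ)+O\big(n^{-9/2}+n^{-6}+n^{-8}\big),$$
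with the error measured in operator norm. The matrices $\mathcal L^\circ$ at different times commute and are nonnegative. So the homogeneous evolution multiplies $Z$ on both sides by a contraction. Duhamel's formula gives $\|X\|\lesssim n\cdot n^{-9/2}=n^{-7/2}$.

All four inequalities are therefore strict at $\tau$ when $\lambda$ is small. ∎

## 4. Proof of Theorem 2

**(a)** Apply Proposition 4 at $t=\lambda^2$ on an $e^{-3n}$-net of spectral parameters, and transfer to $\mathbb Z^d$ using (1). The net has $O(e^{6n})$ points. Between net points, use that $G$ is $e^{2n}$-Lipschitz and $M$ is $C\lambda^{-4}$-Lipschitz in $z$.

**(b)** If $H\psi=E\psi$, then $|\psi(x)|^2\le\eta\operatorname{Im}G_{xx}(E+i\eta)$. Take $\eta=e^{-n}$.

**(c)** At $t=\lambda^2$ we have $r=\eta/a$ and $s=\eta/\mu$. The matrix $\mathbb E\mathcal L$ is translation invariant. We always have $\|\mathcal L\|\lesssim e^n$, while the nonzero eigenvalues of $\mathcal L^\circ$ are at least $cL^{-2}$. So the exceptional event in Proposition 4 contributes a relative error $O(e^{-c'n^2})$.

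By (B4) and (1), for $k\in(2\pi/L)\mathbb Z^d$,
$$\frac\eta a\sum_{x\in\mathbb Z^d}(1-\cos k\cdot x)\,\mathbb E|G_{0x}(z)|^2=\big(1+O(n^{-3})\big)\frac{\phi(k)}{s+(1-s)\phi(k)}.\tag{18}$$
By (1), the terms with $|x|>e^{2n}$ are negligible, both here and in the sum defining $\phi$.

Take $k=2\pi e_j/L$. Then $\phi(k)\le e^{-n}s$, and $1-\cos k\cdot x=\frac12(k\cdot x)^2(1+O(e^{-2n}))$ for $|x|\le e^{2n}$. Summing over $j$ gives
$$\eta^2\sum_x|x|^2\,\mathbb E|G_{0x}|^2=\big(1+O(n^{-3})\big)\,\mu^2\sum_x|x|^2|M_{0x}|^2 .$$
Lemma 3(4) completes the proof.

**(d)** Put $\eta=1/(2T)$ and $k=\lambda q/\sqrt T$. By Plancherel in time and reflection symmetry,
$$\mathbb E\,e^{ik\cdot x_T}=\int_{\mathbb R}\frac\eta\pi\sum_x\cos(k\cdot x)\,\mathbb E|G_{0x}(E+i\eta)|^2\,dE.\tag{19}$$
Let $E\in I$. At $k=0$ the integrand is $\pi^{-1}\mathbb E\operatorname{Im}G_{00}=\rho_0(E)+o(1)$. Rounding $k$ to the dual lattice changes the integrand by $O(e^{-n})$, by (1).

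We have $s\to0$ and $|k|/\mu\to0$. Lemma 3(4) and the lattice symmetries give
$$\phi(k)=(1+o(1))\frac{\nu(E)|k|^2}{4d\rho_0(E)\mu^2},\qquad\text{so}\qquad\frac{\phi(k)}s\to\beta(E)|q|^2 .$$
By (18), the integrand in (19) converges uniformly on $I$ to $\rho_0/(1+\beta|q|^2)$.

The modulus of the integrand is at most its value at $k=0$, and that value integrates to $1$ over $\mathbb R$. Finite unions of admissible intervals $I$ carry $\rho_0$-mass arbitrarily close to $1$. So the remaining energies contribute arbitrarily little. ∎

## 5. The complex translation: proof of Theorem 1

Let $d\in\{2,3\}$ and $E\in I$. For imaginary parts at least $e^{-n}$, the first assertion follows from Theorem 2(a) and the bound $|G_{0x}|\le e^n$. So fix $0<\eta'<\eta:=e^{-n}$ and write $G=G(E+i\eta)$. Set
$$\ell=\eta^{-3/5},\qquad \Gamma_y=\eta'+(\eta-\eta')\min\{1,\ell^2/|y|^2\},\qquad h=\frac{\Gamma-\eta'}\lambda .$$
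Since $d\le3$, the function $h$ is square summable, with
$$\|h\|_2^2\lesssim\lambda^{-2}\eta^2\ell^3=\lambda^{-2}\eta^{1/5}\ll1.\tag{20}$$
This is the only place where $d\le3$ is used.

**The translation.** Let $G^\Gamma=(H-E-i\Gamma)^{-1}$. As a function of finitely many of the $V_y$, the entry $G_{0x}(E+i\eta')$ is holomorphic and bounded by $1/\eta'$ on $\{\operatorname{Im}V_y\le0\}$. Translating the contours $V_y\mapsto V_y-ih_y$ gives
$$\mathbb E\,G_{0x}(E+i\eta')=\mathbb E\big[\Phi\,G^\Gamma_{0x}\big],\qquad \Phi=\exp\Big(i\sum_yh_yV_y+\tfrac12\|h\|_2^2\Big).\tag{21}$$
For finitely supported truncations of $h$, this is Cauchy's theorem. As the truncation is removed, the resolvents converge in norm and the weights converge boundedly in probability, which proves (21). By (20),
$$|\Phi|\le2,\qquad \mathbb E|\Phi-1|^2=e^{\|h\|_2^2}-1\lesssim\lambda^{-2}\eta^{1/5}.\tag{22}$$

**Comparing $G^\Gamma$ with $G$.** The Ward identity for $G^\Gamma$ reads
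$$\sum_y\Gamma_y|G^\Gamma_{yx}|^2=\operatorname{Im}G^\Gamma_{xx}.$$
By the rank-one formula, $G^\Gamma_{xx}=(\lambda V_x-\Sigma)^{-1}$, where $\Sigma$ is independent of $V_x$ and $\operatorname{Im}\Sigma>0$. Integrating over $V_x$ gives $\mathbb E\operatorname{Im}G^\Gamma_{xx}\le C/\lambda$.

The profile $\Gamma$ equals $\eta$ for $|y|\le\ell$, and is at least $\eta\ell^2/|y|^2$ elsewhere. Hence
$$\frac{(\eta-\Gamma_y)^2}{\Gamma_y}\le\frac{\eta|y|^2}{\ell^2}.$$
Apply Cauchy–Schwarz to the identity $G^\Gamma-G=-iG(\eta-\Gamma)G^\Gamma$, and then use Theorem 2(c):
$$\mathbb E|G^\Gamma_{0x}-G_{0x}|\le\Big(\frac\eta{\ell^2}\sum_y|y|^2\,\mathbb E|G_{0y}|^2\Big)^{1/2}\big(\mathbb E\operatorname{Im}G_{xx}^\Gamma\big)^{1/2}\lesssim\lambda^{-3/2}\eta^{1/10}.\tag{23}$$
Theorem 2(a) also gives $\mathbb E|G_{0x}|^2\lesssim1$. Combining (21), (22) and (23),
$$\big|\mathbb EG_{0x}(E+i\eta')-\mathbb EG_{0x}(E+i\eta)\big|\lesssim\lambda^{-3/2}e^{-n/10},$$
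uniformly in $x$ and in $\eta'\in(0,\eta)$. Between these two spectral parameters, $M$ changes by $O(\lambda^{-4}e^{-n})$. This proves $|\mathbb EG_{0x}(z)-M_{0x}|\le3n^{-8}$ on all of $\mathcal D$.

**The density of states.** For almost every $E$,
$$\rho_\lambda(E)=\lim_{\eta'\downarrow0}\pi^{-1}\mathbb E\operatorname{Im}G_{00}(E+i\eta').$$
Since $\operatorname{Im}M_{00}=\pi\rho_0(E)+O(\lambda^2)$, we get
$$|\rho_\lambda-\rho_0|\le\tfrac3\pi n^{-8}+O(\lambda^2)\le n^{-8}=\lambda^{2/(25d)}$$
almost everywhere on $I$. This gives $\mathcal N_\lambda(J)\le C|J|$ for $\lambda\le\lambda_0$. Wegner's estimate covers $\lambda>\lambda_0$, in every dimension.

**Dimensions $d\ge4$.** Let $\lambda\le\lambda_0$ and $\eta=e^{-n}$. For $E\in I$, Theorem 2(a) gives
$$\mathcal N_\lambda([E-\eta,E+\eta])\le2\eta\,\mathbb E\operatorname{Im}G_{00}(E+i\eta)\lesssim\eta .$$
By covering, $\mathcal N_\lambda(J)\lesssim|J|$ whenever $|J|\ge e^{-n}$. If $|J|<e^{-n}$, then $\lambda^{-1}=n^{100d}\le\log^{100d}(1/|J|)$, and Wegner's estimate gives the claim. ∎
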